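\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{problem}{Main Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\der}{\partial}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fq}{\mathfrak{q}}

\begin{document}

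\title[Stationary fluids without axial symmetry]
{Stationary self-gravitating perfect fluids without axial symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth, stationary, asymptotically flat solutions of the Einstein--Euler system whose only Killing fields are the time translations. We also construct smooth steady solutions of the three dimensional Euler--Poisson system whose mass is finite and whose density has no continuous symmetry. The pressure may be any sum of two polytropic laws with exponents on either side of $6/5$. The gas fills all of space, and its density decays like $|x|^{-n}$ with $n>5$. A vector stream function converts the steady equations into an elliptic system. In the Newtonian case a cancellation between its coupling terms makes it a gradient system, and solutions bifurcate from every linear mode with polyhedral symmetry.
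\end{abstract}

\maketitle

\section{Introduction and Main Results}

Time-independent states of a self-gravitating barotropic gas in $\R^3$ solve the Euler--Poisson system
\begin{equation}\label{EP}
\Div(\rho v)=0,\qquad \rho\, v\cdot\nabla v+\nabla p=-\rho\nabla\Phi,\qquad \Delta\Phi=\rho .
\end{equation}
Here $\rho$ is the density, $v$ the velocity, $p=p(\rho)$ the pressure and $\Phi$ the gravitational potential. The gravitational constant is normalized to $1/4\pi$. Let $h=\int_0^\rho p'(s)s^{-1}ds$ be the enthalpy. In general relativity, with speed of light $1/\nu$, the same gas obeys the Einstein--Euler system
\begin{equation}\label{EE}
\left\{
\begin{aligned}
&\Ric(g)=2\nu^4\big(T-\tfrac12(\operatorname{tr}_gT)\,g\big),\qquad \Div_g(\rho u)=0,\\
&T=\nu^{-2}\rho\mu\; u^\flat\otimes u^\flat+p\,g,\qquad \mu=1+\nu^2h,\qquad g(u,u)=-1 .
\end{aligned}\right.
\end{equation}
Now $g$ is a Lorentzian metric on $\R^4=\{(x^0,x)\}$, $u$ is the four-velocity and $\rho$ is the rest mass density. A solution is \emph{stationary} if it does not depend on $x^0$ and $\der_0$ is timelike.

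Equilibrium often forces symmetry. Static stellar models are spherical under general hypotheses \cite{Ma}. Lindblom \cite{Li1} showed that stationary relativistic stars made of a viscous, heat conducting fluid are axisymmetric. Without dissipation there is a classical exception: the Dedekind ellipsoids of a homogeneous incompressible Newtonian liquid keep a triaxial shape by means of internal motion \cite{Ch}. It is an old question whether such a state can exist in a compressible gas, or in general relativity; see \cite{IM,Li2,GP}. Post-Newtonian approximations were computed in \cite{CE,GP}, and numerical models of compressible configurations in \cite{UE}. The existence theorems for rotating stars, such as \cite{AB,JM,SW} for \eqref{EP} and \cite{He} for \eqref{EE}, produce axisymmetric solutions. The binary stars of \cite{Mc} are steady only in a rotating frame, and the asymmetric relativistic bodies of \cite{ABS} are elastic. We know of no earlier existence theorem for an isolated stationary state without axial symmetry, either for \eqref{EP} or for \eqref{EE}.

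This paper proves such a theorem for both systems. We take
\begin{equation}\label{eos}
p=K_1\rho^{\gamma_1}+K_2\rho^{\gamma_2},\qquad K_1,K_2>0,\qquad 1<\gamma_1<\tfrac65<\gamma_2,
\end{equation}
and put $n=1/(\gamma_1-1)>5$. Write $\rho=R(h)$ for the inverse of the enthalpy. As a function of $\log\rho$, the quantity $\log h$ is strictly convex, its slope increases from $\gamma_1-1$ to $\gamma_2-1$, and all its derivatives are bounded. Hence
\begin{equation}\label{R}
\begin{aligned}
&\theta(h):=hR'(h)/R(h)\ \text{ decreases strictly from $n$ to a limit less than $5$},\\
&R(h)\asymp h^n\ \text{ on }(0,1],\qquad |h^jR^{(j)}(h)|\le C_jR(h)\ \text{ on }(0,\infty).
\end{aligned}
\end{equation}
Our solutions lie near a static gas ball, which we describe first.

\subsection{Spherically symmetric solutions of \eqref{EP}}
Set $r=|x|$ and $\jx=(1+r^2)^{1/2}$. If $w>0$ tends to zero at infinity and
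\begin{equation}\label{LE}
-\Delta w=R(w)\quad\text{in }\R^3,
\end{equation}
then $(\rho,v,\Phi)=(R(w),0,-w)$ solves \eqref{EP}.

\begin{proposition}\label{prop-w}
There is a smooth, positive, radial solution $w$ of \eqref{LE} with the following properties.
\begin{itemize}
\item[(a)] $w'<0$ for $r>0$, and $rw$ and $-r^2w'$ have the same positive limit as $r\to\infty$. Also $|D^jw|\le C_j\jx^{-1-j}$ for all $j$.
\item[(b)] Let $L=-\Delta-R'(w)$. Suppose that $L\xi=0$, that $|\xi|+\jx|\nabla\xi|\le C\jx^{-1}$, and that $\xi$ has no spherical harmonic component of degree one. Then $\xi=0$.
\end{itemize}
\end{proposition}

\begin{proof}
Extend $R$ to an odd function and let $P(s)=\int_0^sR$. By \eqref{R}, $R(s)=o(s^5)$ both as $s\to0$ and as $s\to+\infty$. In this situation the zero mass theorem of Berestycki and Lions \cite[Section 5]{BL} provides a positive, radial, nonincreasing solution $w\in\dot H^1\cap C^2$ of \eqref{LE}. It minimizes $\int|\nabla\xi|^2$ among all $\xi\in\dot H^1(\R^3)$ with $\int P(\xi)=\int P(w)$. It is smooth because $w>0$, and
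\begin{equation}\label{mass}
-r^2w'(r)=\int_0^rR(w(t))\,t^2\,dt .
\end{equation}
A radial function in $\dot H^1$ is $O(r^{-1/2})$. If $w=O(r^{-a})$ with $a\ge\frac12$ and $na\le3$, then \eqref{mass} gives $w=O(r^{2-na}\log r)$, and $na-2\ge a+\frac{n-5}2$. After finitely many steps we reach $na>3$. The integral in \eqref{mass} then converges as $r\to\infty$, which gives the two limits in (a). The derivative bounds follow from \eqref{R} and rescaled interior estimates.

For (b), note that $|R'(s)|\le Cs^4$, so $\int P$ is a $C^2$ functional on $\dot H^1$. The minimizing property of $w$ gives
\begin{equation}\label{second}
\fq(\zeta):=\int|\nabla\zeta|^2-R'(w)\zeta^2\,dx\ge0\qquad\text{if }\zeta\in\dot H^1,\ \int R(w)\zeta\,dx=0 .
\end{equation}
Let $Y_l$ denote a spherical harmonic of degree $l$ with unit $L^2(S^2)$ norm. A component $f(r)Y_l$ of $\xi$ is again annihilated by $L$, so
\begin{equation}\label{poinc}
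0=\fq(fY_l)=\fq(fY_1)+\big(l(l+1)-2\big)\int_0^\infty f^2\,dr\qquad(l\ge2).
\end{equation}
By \eqref{second}, $\fq(fY_1)\ge0$, and hence $f=0$. Thus $\xi$ is radial.

Assume $\xi\neq0$. If $\xi$ had two zeros $0<r_1<r_2$, some nonzero combination $\zeta$ of $\xi\mathbf 1_{\{r<r_1\}}$ and $\xi\mathbf 1_{\{r_1<r<r_2\}}$ would satisfy $\int R(w)\zeta=0$ and $\fq(\zeta)=0$. By \eqref{second}, $L\zeta=\beta R(w)$ for a constant $\beta$. Since $\zeta$ vanishes for $r>r_2$, we get $\beta=0$ and then $\zeta=0$, a contradiction. So $\xi$ has at most one positive zero.

Multiplying $L(x\cdot\nabla w)=2R(w)$ and $Lw=(1-\theta(w))R(w)$ by $\xi$ and integrating gives
\[
\int\xi R(w)\,dx=\int\xi R(w)\theta(w)\,dx=0 .
\]
Therefore $\xi$ changes sign at exactly one radius $r_1$, and
\[
\int\xi R(w)\big(\theta(w)-\theta(w(r_1))\big)\,dx=0 .
\]
This is impossible, because $\theta(w(r))$ is strictly increasing and so the integrand has one sign.
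\end{proof}

The last step is an argument familiar from ground states of Schr\"odinger equations; compare \cite{CGNT}. From now on $w$ is fixed and $\rho_0=R(w)$. Then $\rho_0\asymp\jx^{-n}$ and $r\rho_0'/\rho_0\to-n$.

\subsection{Main theorems}
Let $G\subset SO(3)$ be the rotation group of the tetrahedron, the octahedron or the icosahedron. It acts irreducibly on $\R^3$. The least positive degree $l_0$ of a $G$-invariant spherical harmonic is $3$, $4$ or $6$ respectively, and the invariant harmonics of that degree form a line \cite{Me}. A function or tensor field is \emph{$G$-symmetric} if it is invariant under the maps $(x^0,x)\mapsto(x^0,Ox)$, $O\in G$.

For an integer $j\ge0$ and $\sigma\in\R$, let $C^j_\sigma$ be the space of functions on $\R^3$ with finite norm
\[
\|f\|_{j,\sigma}=\sup_{x\in\R^3}\ \jx^\sigma\,\big\|f\big(x+\tfrac12\jx\,\cdot\,\big)\big\|_{C^{j,1/2}(B_1)} .
\]
We use the following standard facts. The third follows from the Newtonian kernel and rescaled Schauder estimates \cite{GT}.
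\begin{itemize}
\item[(F1)] Multiplication maps $C^j_\sigma\times C^j_\tau$ to $C^j_{\sigma+\tau}$, and $\nabla$ maps $C^{j+1}_\sigma$ to $C^j_{\sigma+1}$. The inclusion $C^{j+1}_\tau\subset C^j_\sigma$ is compact if $\tau>\sigma$.
\item[(F2)] If all derivatives $\jx^{|\beta|}\der_x^\beta\der_\zeta^if(x,\zeta)$ are bounded for $\zeta$ in a ball, then $\zeta\mapsto f(\cdot,\zeta(\cdot))$ is a smooth map from the corresponding open subset of $C^j_0$ to $C^j_0$.
\item[(F3)] The Newtonian potential $(-\Delta)^{-1}:C^j_4\to C^{j+2}_1$ is bounded.
\end{itemize}

\begin{problem}
Find a smooth solution of \eqref{EP} with finite mass, and a smooth stationary asymptotically flat solution of \eqref{EE}, that are not axisymmetric about any axis.
\end{problem}

Let $\eta$ be the Minkowski metric.

\begin{theorem}\label{thm-main}
Let $p$ be given by \eqref{eos}, and let $G$ be one of the three groups above.

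{\rm(a) [Newtonian gravity]} There are numbers $0<\lambda_1<\lambda_2<\cdots\to\infty$ with the following property. For each $j$ and each sufficiently small $\eps>0$, the system \eqref{EP} has a smooth $G$-symmetric solution with $\curl v=\lambda\rho v$ for a constant $\lambda$, and
\[
\|\rho-\rho_0\|_{3,n}+\|\Phi+w\|_{3,1}+|\lambda-\lambda_j|\le C_j\eps,\qquad
C_j^{-1}\eps\le\|v\|_{3,3/4}\le C_j\eps .
\]
The flow is subsonic everywhere. Only finitely many rigid motions of $\R^3$ preserve $\rho$.

{\rm(b) [General relativity]} For all sufficiently small $\nu>0$ and $\eps>0$, the system \eqref{EE} has a smooth $G$-symmetric stationary solution on $\R^4$ with
\[
\|g-\eta\|_{3,1}\le C\nu^2,\qquad \|\rho-\rho_0\|_{3,n}\le C(\eps+\nu).
\]
Every Killing field of $g$ is a constant multiple of $\der_0$.
\end{theorem}

In (b), as in (a), the parameter $\eps$ measures the amplitude of the flow; see \eqref{est}. Smallness of $\nu$ means that the gravitational field is weak.

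\begin{remark}\label{rem-extent}
The gas has finite mass but infinite extent. The decay exponent $n$ is as large as one wishes if $\gamma_1$ is close to $1$, and the second exponent may be, for instance, $\gamma_2=5/3$. We do \emph{not} obtain bodies with a surface. At a vacuum boundary the sound speed vanishes, and the ellipticity used below is lost. The Main Problem for compactly supported $\rho$ is left open.
\end{remark}

\begin{remark}
The pressure law enters only through \eqref{R}. Part (b) shows that the conclusion of Lindblom's theorem fails for perfect fluids of infinite extent, even when the solution is smooth, isentropic and arbitrarily close to a static spherical one.
\end{remark}

The method resembles, and takes one cancellation from, the work of Bae, Duan and Xie \cite{BDX} on self-gravitating flows in a plane duct; see also \cite{BDX2}. They use a stream function as the unknown, recover the density from Bernoulli's law including the potential, and arrive at an elliptic system for the stream function and the potential. The two coupling coefficients of that system add up to zero. The attractive term, which has the unfavourable sign, is absorbed by a Poincar\'e inequality.

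Each of these steps has a counterpart here. The stream function becomes a vector field, and the flow is taken to be of Beltrami type, so that no transport equation remains. The attractive term is controlled in \eqref{poinc} by the spectral gap on spheres. The cancellation makes the equation for the mass flux a gradient system (Lemma \ref{lem-energy}), which yields solutions at eigenvalues of any multiplicity. Part (b) uses a simple eigenvalue and does not need this last step.

Several other tools are classical. The linear modes are weighted versions of the fields of Chandrasekhar and Kendall \cite{CK}. The bifurcation arguments are those of \cite{CR} and of \cite{Bo,Ra}. The passage from Newtonian to relativistic solutions in harmonic coordinates follows the pattern of \cite{He,ABS}.

Constants depend on $p$, $G$ and the index $j$, but not on $\eps$ or $\nu$. Section \ref{sec-2} reformulates both systems as one elliptic problem and deduces Theorem \ref{thm-main} from its solvability, Theorem \ref{thm-red}. The linearized problem is studied in Section \ref{sec-3}, and Theorem \ref{thm-red} is proved in Section \ref{sec-4}.

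\section{Stream function formulation for the problem}\label{sec-2}

\subsection{The reduced system and proof of Theorem \ref{thm-main}}
Greek indices run from $0$ to $3$ and Latin indices from $1$ to $3$. The operators $\Div$, $\curl$ and $\Delta$ without subscript are Euclidean. We look for the metric and the one-form $\varpi=\mu u^\flat$ in the form
\begin{equation}\label{ansatz}
g=\eta+\nu^2k(x),\qquad \varpi=-dx^0+\nu\,v_i(x)\,dx^i .
\end{equation}
That $\varpi(\der_0)$ is constant is the relativistic Bernoulli law. The inverse metric is
\[
g^{\alpha\beta}=\eta^{\alpha\beta}+\nu^2\kappa^{\alpha\beta},\qquad \kappa=-\eta^{-1}k(\eta+\nu^2k)^{-1}.
\]
The condition $g(u,u)=-1$ reads
\begin{equation}\label{bern}
h+\tfrac12\nu^2h^2=b:=-\tfrac12\kappa^{00}+\nu\kappa^{0i}v_i-\tfrac12g^{ij}v_iv_j .
\end{equation}
We therefore define $h=2b/(1+\sqrt{1+2\nu^2b})$, $\rho=R(h)$, $\mu=1+\nu^2h$, and the mass flux
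\begin{equation}\label{flux}
m^i=\sqrt{-\det g}\ \rho\,\mu^{-1}\big(g^{ij}v_j-\nu\kappa^{0i}\big).
\end{equation}
For $\nu>0$ this equals $\nu^{-1}\sqrt{-\det g}\,\rho u^i$. We impose
\begin{equation}\label{belt}
\Div m=0,\qquad \curl v=\lambda m,
\end{equation}
where $\lambda$ is an unknown constant.

Put $H_\alpha=g_{\alpha\beta}g^{\gamma\delta}\Gamma^\beta_{\gamma\delta}$, and regard $H$ as a one-form in the given coordinates. The Ricci tensor has the well known expression \cite{CB}
\begin{equation}\label{ricci}
\Ric_{\alpha\beta}=-\tfrac12g^{\gamma\delta}\der_\gamma\der_\delta g_{\alpha\beta}+\tfrac12(\nabla_\alpha H_\beta+\nabla_\beta H_\alpha)+\cQ_{\alpha\beta}(g,\der g).
\end{equation}
Here $\cQ$ is a quadratic form in $\der g$ with coefficients smooth in $g$, and it commutes with linear changes of coordinates. Omitting the terms in $H$ from the first equation of \eqref{EE} and dividing by $\nu^2/2$, we obtain
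\begin{equation}\label{redE}
\begin{aligned}
-\Delta k=\cS(k,v,\nu):={}&\nu^2\kappa^{ij}\der_i\der_jk-2\nu^2\cQ(g,\der k)\\
&+4\rho\mu^{-1}\varpi\otimes\varpi+2(\rho\mu-2\nu^2p)\,g .
\end{aligned}
\end{equation}

All these formulas make sense at $\nu=0$. There $\cS=2\rho I$, where $I$ is the $4\times4$ identity matrix. So a decaying solution has $k=2WI$, with
\begin{equation}\label{newton}
-\Delta W=\rho,\qquad \rho=R(h),\qquad h=W-\tfrac12|v|^2,\qquad m=\rho v .
\end{equation}

Let $\cX$ be the space of $G$-symmetric vector fields in $C^3_{3/4}$. It carries the continuous inner product
\[
\langle y,y'\rangle=\int\rho_0\,y\cdot y'\,dx,\qquad |y|_0=\langle y,y\rangle^{1/2}.
\]
For $\lambda>0$ let
\[
\cN(\lambda)=\{\be\in\cX:\ \curl\be=\lambda\rho_0\be\}.
\]
By Proposition \ref{prop-lin} below, this space is nontrivial exactly for $\lambda$ in a sequence $\lambda_1<\lambda_2<\cdots$. The spaces $\cN_j=\cN(\lambda_j)$ have finite dimension.

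\begin{theorem}\label{thm-red}
Suppose either that $\nu=0$ and $j\ge1$, or that $j=1$ and $\nu>0$ is sufficiently small. For every sufficiently small $\eps>0$, the system \eqref{belt}, \eqref{redE} has a smooth $G$-symmetric solution $(k,v,\lambda)$. Moreover there is $\be\in\cN_j$ with $|\be|_0=1$ such that
\begin{equation}\label{est}
\begin{aligned}
&\|k-2wI\|_{3,1}+\|h-w\|_{3,1}+\|\rho-\rho_0\|_{3,n}+|\lambda-\lambda_j|\\
&\qquad+\|\eps^{-1}v-\be\|_{3,3/4}+\|\eps^{-1}\rho_0^{-1}m-\be\|_{3,3/4}\le C(\eps+\nu).
\end{aligned}
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm-main}]
(a) Take $\nu=0$ in Theorem \ref{thm-red} and set $\Phi=-W$. Since $v\times\curl v=0$,
\[
v\cdot\nabla v=\nabla\tfrac12|v|^2=-\nabla h-\nabla\Phi .
\]
So \eqref{EP} holds, and the stated bounds follow from \eqref{est}. The square of the Mach number is
\[
|v|^2/p'(\rho)=\theta(h)|v|^2/h\le C\eps^2\jx^{-1/2}.
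\]

The unit sphere of $\cN_j$ is compact, and by Proposition \ref{prop-lin}(c) none of its elements has radial modulus. By \eqref{est}, $|v|$ is not radial for small $\eps$. Then $\rho$ is not radial either, for otherwise $W$, $h$ and $|v|^2=2(W-h)$ would all be radial.

A rigid motion that preserves $\rho$ fixes the centre of mass, which is the origin by $G$-symmetry. Such motions form a closed subgroup of $O(3)$ containing $G$. Its Lie algebra is a $G$-invariant subspace of $\mathfrak{so}(3)\cong\R^3$, so it is $\{0\}$ or $\mathfrak{so}(3)$. The second case has just been excluded. Hence the group is finite.

\smallskip
(b) Take $j=1$ and $\nu>0$. Define $g$ and $u$ by \eqref{ansatz}.

\emph{Step 1: the fluid equations.} The first equation in \eqref{belt} is $\Div_g(\rho u)=0$. The two-form $d\varpi=\nu\,d(v_idx^i)$ has only spatial components. By the second equation in \eqref{belt}, the spatial part of $u$ lies in its kernel. So $\iota_ud\varpi=0$. Using $dp=\nu^{-2}\rho\,d\mu$ and $u^\alpha\nabla_\beta\varpi_\alpha=-\nabla_\beta\mu$, we find
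\[
\Div_gT=\nu^{-2}\big(\varpi\Div_g(\rho u)+\rho\,\iota_ud\varpi\big)=0 .
\]

\emph{Step 2: the gauge condition.} By \eqref{ricci} and \eqref{redE},
\[
\Ric_{\alpha\beta}-\tfrac12(\nabla_\alpha H_\beta+\nabla_\beta H_\alpha)=2\nu^4\big(T-\tfrac12(\operatorname{tr}_gT)g\big)_{\alpha\beta}.
\]
Step 1 and the contracted Bianchi identity give
\[
\nabla^\beta\nabla_\beta H_\alpha+\Ric_\alpha{}^\beta H_\beta=0 .
\]
The form $H$ is independent of $x^0$ and belongs to $C^2_2\subset C^2_1$. Also $\|g-\eta\|_{3,1}\le C\nu^2$. Writing the last equation in coordinates and using (F1), we get $\|\Delta H\|_{0,4}\le C\nu^2\|H\|_{2,1}$. Liouville's theorem and (F3) then give $\|H\|_{2,1}\le C\nu^2\|H\|_{2,1}$. So $H=0$ for small $\nu$, and \eqref{EE} holds.

\emph{Step 3: Killing fields.} Let $Z$ be a Killing field. By \eqref{EE} it preserves $T$. This tensor has $p$ as a triple eigenvalue, and $u$ spans the remaining eigenspace. Hence $Z$ preserves $\rho$ and $\varpi$.

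The function $w$ has a unique maximum, at $x=0$, and this maximum is nondegenerate. By $G$-symmetry $\nabla h(0)=0$. So \eqref{est} shows that $\rho$ attains its maximum only on the line $\ell=\{x=0\}$. Thus $Z$ is tangent to $\ell$, say $Z=f(x^0)\der_0$ there. Along $\ell$ the Killing equation gives $0=g(\nabla_{\der_0}Z,\der_0)=f'g_{00}$, so $f$ is constant. It remains to show that the space $\mathfrak g$ of Killing fields vanishing on $\ell$ is trivial.

Let $o$ be the origin of $\R^4$. By $G$-symmetry, $g_{0i}(o)=0$ and $g_{ij}(o)$ is a multiple of $\delta_{ij}$. A field $Z\in\mathfrak g$ is determined by $\nabla Z(o)$, which is skew and annihilates $\der_0$. So $\mathfrak g$ is identified with a $G$-invariant subspace of $\mathfrak{so}(3)$. Suppose that it is not trivial. Then it is all of $\mathfrak{so}(3)$.

The Christoffel symbols are $O(\nu^2)$ in $C^1$. Hence, for small $\nu$, the map $\exp_o$ is a diffeomorphism from the Euclidean ball of radius $2$ onto a set containing the Euclidean unit ball. In these normal coordinates $(\tau,X)$, the fields of $\mathfrak g$ are the infinitesimal rotations of $X$. So $\varpi$ is rotation invariant, and for $X\ne0$ it has the form $A(\tau,|X|)\,d\tau+B(\tau,|X|)\,d|X|$. It follows that $\varpi\wedge d\varpi=0$ on the unit ball.

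On the other hand, the part of $\varpi\wedge d\varpi$ that contains $dx^0$ is $-\nu\,dx^0\wedge d(v_idx^i)$. Thus $\lambda m=\curl v=0$ on $B_1$. For small $\eps$ and $\nu$ this contradicts \eqref{est} and Proposition \ref{prop-lin}(c).
\end{proof}

\subsection{Problem for the perturbations}
We now express the gravitational field and the velocity in terms of the mass flux. All spaces below consist of $G$-symmetric objects, and $\nu$ is allowed to have either sign.

\begin{lemma}\label{lem-k}
For $(v,\nu)$ near $(0,0)$ in $\cX\times\R$, equation \eqref{redE} has a unique solution $k=k(v,\nu)$ near $2wI$ in $C^3_1$. The maps
\[
k(v,\nu),\ h\in C^3_1,\qquad \rho\in C^3_n,\qquad \cM(v,\nu):=m/\rho_0\in\cX
\]
are smooth in $(v,\nu)$. Moreover $\cM(0,\nu)=0$ and $D_v\cM(0,0)=\mathrm{Id}$.
\end{lemma}

\begin{proof}
By (F1) and (F2), $h\in C^3_1$ depends smoothly on $(k,v,\nu)$ near $(2wI,0,0)$, where it equals $w$. Here we use $|v|^2\in C^3_{3/2}\subset C^3_1$. So $\zeta=h/w-1$ is small in $C^3_0$.

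By \eqref{R} and Proposition \ref{prop-w}(a), the functions $R(w(1+\zeta))/\rho_0$ and $P(w(1+\zeta))/(w\rho_0)$ satisfy the hypothesis of (F2) for $|\zeta|\le\frac12$. Therefore $\rho/\rho_0$ and $p/(w\rho_0)$ are smooth maps into $C^3_0$. It follows that $\cS\in C^1_4$ and $m/\rho_0\in\cX$ depend smoothly on $(k,v,\nu)$.

By (F3), equation \eqref{redE} is equivalent to $k-(-\Delta)^{-1}\cS=0$ in $C^3_1$. The derivative of the left side in $k$ at $(2wI,0,0)$ is
\[
\dot k\longmapsto\dot k-(-\Delta)^{-1}\big(R'(w)\dot k_{00}\big)\,I .
\]
This is a compact perturbation of the identity, because $R'(w)\dot k_{00}\in C^3_n$ and $n>4$. If $\dot k$ lies in the kernel, then $L\dot k_{00}=0$. The function $\dot k_{00}$ is $G$-invariant, so it has no component of degree one. Proposition \ref{prop-w}(b) gives $\dot k_{00}=0$, and then $\dot k=0$. The implicit function theorem now yields $k(v,\nu)$.

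Equation \eqref{redE} is invariant under the time reversal $(k_{0i},v)\mapsto(-k_{0i},-v)$. By uniqueness, $k_{0i}(0,\nu)=0$. Then $\kappa^{0i}=0$, and $\cM(0,\nu)=0$ by \eqref{flux}. Finally $\cM(v,0)=(\rho/\rho_0)v$, which gives the derivative.
\end{proof}

By the inverse function theorem, the equation $y=\cM(v,\nu)$ has a smooth local solution $v=\cV(y,\nu)$, with
\begin{equation}\label{V}
\cV(0,\nu)=0,\qquad D_y\cV(0,0)=\mathrm{Id}.
\end{equation}
Define
\[
\cY=\{y\in\cX:\ \Div(\rho_0y)=0\},\qquad \cK y=\curl(-\Delta)^{-1}(\rho_0y).
\]
For $y\in\cY$ we have $\curl\cK y=\rho_0y$. Thus $\cK y$ is the vector stream function of the mass flux $m=\rho_0y$. The system \eqref{belt}, \eqref{redE} is solved once we find a small $y\in\cY$ and a number $\lambda$ such that
\begin{equation}\label{stream}
\cV(y,\nu)-\lambda\,\cK y\quad\text{is a gradient.}
\end{equation}

\section{Linear problem}\label{sec-3}

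At $y=0$ and $\nu=0$, the linearization of \eqref{stream} is the equation that defines $\cN(\lambda)$.

\begin{proposition}\label{prop-lin}
\begin{itemize}
\item[(a)] The numbers $\lambda>0$ with $\cN(\lambda)\ne\{0\}$ form a sequence $\lambda_1<\lambda_2<\cdots\to\infty$, and each $\cN_j$ has finite dimension.
\item[(b)] $\dim\cN_1=1$.
\item[(c)] If $0\ne\be\in\cN_j$, then $\be$ does not vanish identically on $B_1$, and $|\be|$ is not a radial function.
\end{itemize}
\end{proposition}

We begin with a Helmholtz decomposition for the weight $\rho_0$.

\begin{lemma}\label{lem-proj}
There is a bounded projection $\Pi:\cX\to\cY$ whose kernel consists of the gradients in $\cX$. It is orthogonal with respect to $\langle\cdot,\cdot\rangle$.
\end{lemma}

\begin{proof}
If $\nabla\varphi\in\cX$, then $\varphi=O(\jx^{1/4})$. Integration by parts gives $\langle y,\nabla\varphi\rangle=0$ for $y\in\cY$, since the boundary term on $\der B_t$ is $O(t^{3/2-n})$. So it suffices to find, for $F\in\cX$ with $\|F\|_{3,3/4}\le1$, a function $\varphi$ with $\|\nabla\varphi\|_{3,3/4}\le C$ and $\Div(\rho_0\nabla\varphi)=\Div(\rho_0F)$. The field $\nabla\varphi$ is then unique, hence $G$-symmetric, and we set $\Pi F=F-\nabla\varphi$.

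The equation reads $\mathcal L\varphi=f$, where
\[
\mathcal L=\Delta+\nabla\log\rho_0\cdot\nabla,\qquad f=\Div F+\nabla\log\rho_0\cdot F,\qquad \|f\|_{2,7/4}\le C .
\]
Since $r\rho_0'/\rho_0\to-n$, there is $r_0\ge1$ such that
\[
\mathcal L\,r^{1/4}=\tfrac14\big(\tfrac54+r\rho_0'/\rho_0\big)r^{-7/4}\le-\tfrac12r^{-7/4}\qquad(r\ge r_0).
\]
For $t>2r_0$, let $\varphi_t$ solve the equation in $B_t$ with $\der_r\varphi_t=F\cdot x/r$ on $\der B_t$ and with mean zero on $B_{2r_0}$. Then
\[
\int_{B_t}\rho_0|\nabla\varphi_t|^2\,dx\le|F|_0^2\le C .
\]
The Poincar\'e inequality and interior estimates give $|\varphi_t|\le C$ on $\overline{B_{r_0}}$.

Choose $C_1$ large, independently of $t$. Then $\pm\varphi_t-C_1r^{1/4}$ is a strict subsolution in $\{r_0<r<t\}$. It is negative on the inner sphere and has negative outward derivative on the outer sphere. By the maximum principle, $|\varphi_t|\le C_1r^{1/4}$ in this shell. Rescaled interior Schauder estimates allow us to let $t\to\infty$ along a subsequence. The limit satisfies $\|\varphi\|_{4,-1/4}\le C$.
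\end{proof}

Set $S=\Pi\cK:\cY\to\cY$. By Lemma \ref{lem-proj}, $\cN(\lambda)=\ker(\mathrm{Id}-\lambda S)$.

\begin{lemma}\label{lem-S}
The operator $S$ is compact, injective, and symmetric with respect to $\langle\cdot,\cdot\rangle$. If $\cY'\subset\cY$ is a closed invariant subspace and $0\ne y\in\cY'$, then $S$ has an eigenvector in $\cY'$ with a real eigenvalue of modulus at least $|Sy|_0/|y|_0$.
\end{lemma}

\begin{proof}
The map $y\mapsto\rho_0y$ is compact from $\cX$ to $C^2_4$, and $\curl(-\Delta)^{-1}$ maps $C^2_4$ to $C^3_2$. So $S$ is compact. If $Sy=0$, then $\rho_0y=\curl\cK y=0$. The expression
\[
\langle Sy,y'\rangle=\int\curl(-\Delta)^{-1}(\rho_0y)\cdot\rho_0y'\,dx
\]
is symmetric in $y$ and $y'$.

For the last claim we argue as in \cite{La}. Let $|y|_0=1$. Then $|S^iy|_0^2=\langle S^{2i}y,y\rangle\le|S^{2i}y|_0$. Hence
\[
|Sy|_0^{\,N}\le|S^Ny|_0\le C\|S^Ny\|_{3,3/4}\qquad(N=2,4,8,\dots).
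\]
So the spectral radius of $S$ on $\cY'$ is at least $|Sy|_0>0$. By compactness it is the modulus of an eigenvalue, which is real by symmetry.
\end{proof}

The next lemma is the form that the cancellation of \cite{BDX} takes here. It concerns the linearization at an arbitrary small flow.

\begin{lemma}\label{lem-energy}
For $y$ near $0$ in $\cX$, the operator $D_y\cV(y,0)$ is symmetric with respect to $\langle\cdot,\cdot\rangle$.
\end{lemma}

\begin{proof}
It is enough to prove this for the inverse $D_v\cM(v,0)$. In \eqref{newton}, regard $m$ and $\rho$ as functions of $(v,W)$. The coupling coefficients are $\der_Wm=R'(h)v$ and $\der_v\rho=-R'(h)v$, so
\[
\der_Wm+\der_v\rho=0 .
\]
Let $\dot v_1,\dot v_2\in\cX$. The corresponding variations $\dot W_a\in C^3_1$ and $\dot m_a=\rho_0D_v\cM\,\dot v_a$, $a=1,2$, satisfy
\[
\begin{aligned}
\dot m_a&=\big(\rho\,\mathrm{Id}-R'(h)\,v\otimes v\big)\dot v_a+R'(h)\,v\,\dot W_a,\\
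-\Delta\dot W_a&=R'(h)\dot W_a-R'(h)\,v\cdot\dot v_a .
\end{aligned}
\]
Multiply the first equation for $a=1$ by $\dot v_2$, multiply the second for $a=2$ by $\dot W_1$, and integrate. The terms containing $R'(h)\dot W_1\,v\cdot\dot v_2$ cancel, and we are left with
\[
\begin{aligned}
\langle D_v\cM\,\dot v_1,\dot v_2\rangle={}&\int\rho\,\dot v_1\cdot\dot v_2-R'(h)(v\cdot\dot v_1)(v\cdot\dot v_2)\,dx\\
&-\int\nabla\dot W_1\cdot\nabla\dot W_2-R'(h)\dot W_1\dot W_2\,dx .
\end{aligned}
\]
The right side is symmetric in the two indices.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-lin}]
Write $\hat x=x/r$, and let $\nabla_S$ be the gradient on the unit sphere. Let $Y$ be a normalized spherical harmonic of degree $l\ge1$, and put $\Lambda=l(l+1)$. For functions $a,b,\psi$ of $r$,
\begin{equation}\label{curl}
\begin{aligned}
&\curl\Big(aY\hat x+b\,\nabla_SY+\frac\psi r\,\hat x\times\nabla_SY\Big)\\
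&\qquad=-\frac{\Lambda\psi}{r^2}\,Y\hat x-\frac{\psi'}r\,\nabla_SY+\frac{(rb)'-a}r\,\hat x\times\nabla_SY .
\end{aligned}
\end{equation}
Every smooth vector field is an orthogonal sum of fields of this type and a radial field. If it is $G$-symmetric, only $G$-invariant harmonics $Y$ occur.

(a) Let $Y$ be invariant of degree $l_0$, and let $\psi\in C_c^\infty(0,\infty)$. Then
\[
y_\psi=\frac\psi r\,\hat x\times\nabla_SY
\]
belongs to $\cY$, so $\cY$ has infinite dimension. Apply Lemma \ref{lem-S} repeatedly to the orthogonal complement of the eigenspaces already found. This gives infinitely many nonzero eigenvalues of $S$. By compactness they have finite multiplicity and tend to zero. The map $y(x)\mapsto y(-x)$ preserves $\cY$ and anticommutes with $S$, so the eigenvalues come in pairs of opposite sign. This proves (a), and shows that $1/\lambda_1$ is the largest modulus of an eigenvalue.

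(b) Define
\[
J_l(\psi)=\int_0^\infty\Big(\psi'^2+\frac{l(l+1)}{r^2}\psi^2\Big)\frac{dr}{\rho_0}\ \Big/\int_0^\infty\rho_0\psi^2\,dr,
\]
and let $J_*$ be the infimum of $J_{l_0}$ over nonzero $\psi\in C_c^\infty(0,\infty)$. The field $y'=\rho_0^{-1}\curl y_\psi$ lies in $\cY$. By \eqref{curl}, $|y'|_0^2=J_{l_0}(\psi)|y_\psi|_0^2$. Also
\[
\langle Sy_\psi,y'\rangle=\int\cK y_\psi\cdot\curl y_\psi\,dx=|y_\psi|_0^2 .
\]
So $|Sy_\psi|_0/|y_\psi|_0\ge J_{l_0}(\psi)^{-1/2}$, and Lemma \ref{lem-S} gives $\lambda_1^2\le J_*$.

Now let $\be\in\cN(\lambda)$. It is smooth, since it solves the elliptic system $\curl\be=\lambda\rho_0\be$, $\Div(\rho_0\be)=0$. Its radial component of degree zero is curl free and therefore vanishes. By \eqref{curl}, every other component satisfies
\begin{equation}\label{ode}
a=-\frac{\Lambda\psi}{\lambda\rho_0r^2},\qquad b=-\frac{\psi'}{\lambda\rho_0r},\qquad
-\Big(\frac{\psi'}{\rho_0}\Big)'+\frac{\Lambda\psi}{\rho_0r^2}=\lambda^2\rho_0\psi .
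\end{equation}
Since $|\be|_0<\infty$, both integrals in $J_l(\psi)$ are finite. Cutoffs $\chi$ with $|\chi'|\le C/r$ approximate $\psi$ in both of them by functions in $C_c^\infty(0,\infty)$. Thus, for a nonzero component,
\[
\lambda^2=J_l(\psi)\ge J_{l_0}(\psi)\ge J_*,
\]
and the first inequality is strict if $l>l_0$. For $\lambda=\lambda_1$ this forces $l=l_0$, and so only one harmonic $Y$ occurs.

For two solutions $\psi_1,\psi_2$ of \eqref{ode} with finite integrals, the Wronskian $(\psi_1'\psi_2-\psi_1\psi_2')/\rho_0$ is constant. By the Cauchy--Schwarz inequality it is integrable against $dr/r$ on $(0,\infty)$, so it is zero. Hence $\dim\cN_1=1$.

(c) Take a nonzero component of $\be$. By \eqref{ode}, the vector $\Xi=(\psi,r\psi')$ satisfies $|r\Xi'|\le C|\Xi|$ on $(0,1]$. Hence $|\Xi|\ge cr^C$ there, with $c>0$. So $\be$ does not vanish to infinite order at the origin, which proves the first claim.

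The lowest homogeneous term in the Taylor series of $\be$ is curl free and divergence free. It is therefore $\nabla q$ for a nonzero $G$-invariant homogeneous harmonic polynomial $q$, of some degree $l\ge l_0\ge3$. Let $Y=q|_{S^2}$, scaled so that $\max Y=1$.

Suppose that $|\be|$ is radial. Then $|\nabla q|$ is constant on $S^2$, that is,
\[
|\nabla_SY|^2+l^2Y^2=l^2 .
\]
Let $\mathsf H$ be the Hessian of $Y$ on $S^2$ at a maximum point. Differentiating the last identity twice at that point gives $\mathsf H^2+l^2\mathsf H=0$. So $\operatorname{tr}\mathsf H$ is $0$, $-l^2$ or $-2l^2$. But $\operatorname{tr}\mathsf H=-l(l+1)$, which is impossible for $l\ge2$.
\end{proof}

\section{Existence for the nonlinear problem}\label{sec-4}

By Lemma \ref{lem-proj}, condition \eqref{stream} is the equation
\begin{equation}\label{F}
\cF(y,\lambda,\nu):=\Pi\cV(y,\nu)-\lambda Sy=0\qquad\text{in }\cY .
\end{equation}
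Fix $j$, and let $\Sigma=\{\be\in\cN_j:|\be|_0=1\}$. Let $\cN_j^\perp$ be the orthogonal complement of $\cN_j$ in $\cY$. It is closed and invariant under $S$, and $\cY=\cN_j\oplus\cN_j^\perp$. The operator $\mathrm{Id}-\lambda_jS$ is injective on $\cN_j^\perp$, so by compactness of $S$ it is invertible there.

\begin{lemma}\label{lem-LS}
There are smooth maps $z(\be,t,\nu)\in\cN_j^\perp$ and $\lambda(\be,t,\nu)\in\R$, defined for $\be\in\Sigma$ and small $|t|$ and $|\nu|$, such that
\[
\|z\|_{3,3/4}+|\lambda-\lambda_j|\le C(|t|+|\nu|)
\]
and such that $y=t(\be+z)$ satisfies
\begin{equation}\label{LS}
\cF(y,\lambda,\nu)\in\cN_j,\qquad \langle\cF(y,\lambda,\nu),\be\rangle=0 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{V}, $\cF(t(\be+z),\lambda,\nu)=t\,\cG$, where
\[
\cG=\Pi\int_0^1D_y\cV\big(\tau t(\be+z),\nu\big)(\be+z)\,d\tau-\lambda S(\be+z)
\]
is smooth in all its arguments. At $t=\nu=0$ it equals $(\mathrm{Id}-\lambda S)(\be+z)$. This vanishes at $(z,\lambda)=(0,\lambda_j)$, and its derivative there is
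\[
(\dot z,\dot\lambda)\longmapsto(\mathrm{Id}-\lambda_jS)\dot z-\lambda_j^{-1}\dot\lambda\,\be .
\]
This is an isomorphism of $\cN_j^\perp\times\R$ onto $\cN_j^\perp\oplus\R\be$. Apply the implicit function theorem to the $\cN_j^\perp$-component of $\cG$ together with $\langle\cG,\be\rangle$. The result is uniform in $\be$, because $\Sigma$ is compact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-red}]
\emph{Step 1: the case $j=1$.} By Proposition \ref{prop-lin}(b), $\cN_1=\R\be$. So \eqref{LS} already implies \eqref{F}. We take $t=\eps$.

\emph{Step 2: the case $\nu=0$.} For small $y\in\cY$ define
\[
E(y)=\int_0^1\langle\cV(\tau y,0),y\rangle\,d\tau,\qquad \mathcal H(y)=\tfrac12\langle Sy,y\rangle .
\]
By Lemma \ref{lem-energy}, $dE(y)\dot y=\langle\cV(y,0),\dot y\rangle$. Together with Lemmas \ref{lem-proj} and \ref{lem-S}, this gives
\begin{equation}\label{grad}
dE(y)\dot y-\lambda\,d\mathcal H(y)\dot y=\langle\cF(y,\lambda,0),\dot y\rangle\qquad(\dot y\in\cY).
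\end{equation}
Let $y(\be,t)=t(\be+z(\be,t,0))$. Then $2\lambda_j\mathcal H(y(\be,t))=t^2\omega(\be,t)$, where $\omega$ is smooth and $\omega(\be,0)=1$. For small $\eps>0$, the equation $t\sqrt{\omega(\be,t)}=\eps$ therefore defines a smooth function $t(\be)=\eps+O(\eps^2)$ on $\Sigma$. The functional $\mathcal H$ is constant along $\be\mapsto y(\be,t(\be))$.

Choose $\be\in\Sigma$ to minimize $E(y(\be,t(\be)))$. Let $\dot\be\in\cN_j$ be orthogonal to $\be$, and let $\dot y$ be the derivative of $y(\be,t(\be))$ in the direction $\dot\be$. Then
\[
dE(y)\dot y=d\mathcal H(y)\dot y=0,\qquad \dot y-t\dot\be\in\R\be\oplus\cN_j^\perp .
\]
By \eqref{grad} and \eqref{LS},
\[
0=\langle\cF,\dot y\rangle=t\,\langle\cF,\dot\be\rangle .
\]
So $\cF$ lies in $\cN_j$ and is orthogonal to all of $\cN_j$. Thus \eqref{F} holds.

\emph{Step 3: estimates.} In both cases put $v=\cV(y,\nu)$ and $k=k(v,\nu)$. Then $m=\rho_0y$, and \eqref{belt} and \eqref{redE} hold. By \eqref{V},
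\[
\|v-y\|_{3,3/4}\le C(\eps+\nu)\,\eps .
\]
Now \eqref{est} follows from Lemmas \ref{lem-k} and \ref{lem-LS}.

\emph{Step 4: smoothness.} In \eqref{bern} and \eqref{flux}, regard $m$ as a function of the point values of $k$ and $v$. Along the solution we have $|\der_vh|\le C(|v|+\nu|k|)$ and $R'(h)\le n\rho/h$. Also
\[
(|v|+\nu|k|)^2/h\le C(\eps+\nu)^2 .
\]
Hence $\der_vm=\rho\,(\mathrm{Id}+O(\eps+\nu))$ uniformly on $\R^3$. By \eqref{stream}, $v=\lambda\cK y+\nabla\varphi$ for some function $\varphi$, and $\Div m=0$ is a quasilinear elliptic equation for $\varphi$.

Suppose that $k,v\in C^{i,1/2}_{\rm loc}$; this is known for $i=3$. Equation \eqref{redE} has principal part $-g^{ab}\der_a\der_bk$, summed over spatial indices, so Schauder theory gives $k\in C^{i+1,1/2}_{\rm loc}$. Since $m\in C^{i,1/2}_{\rm loc}$, the stream function $\cK y$ also belongs to $C^{i+1,1/2}_{\rm loc}$. The equation for $\varphi$ then gives $\varphi\in C^{i+2,1/2}_{\rm loc}$, and so $v\in C^{i+1,1/2}_{\rm loc}$. By induction the solution is smooth.
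\end{proof}

\end{document}
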